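\documentclass[12pt,a4paper]{article}

\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ddb}{\sqrt{-1}\partial\bar{\partial}}
\newcommand{\dtau}{\sqrt{-1}\partial\tau\wedge\bar{\partial}\tau}
\newcommand{\Mb}{\overline{M}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}

\title{Tian--Yau-type metrics from anti-canonical divisors with semipositive normal bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $M$ be the complement of a smooth anti-canonical divisor in a compact K\"ahler manifold of dimension $n\geq3$. If the normal bundle is nef and big, we prove that every K\"ahler class on $M$ contains a complete Ricci-flat K\"ahler metric. This extends a theorem of Song to all dimensions and removes its condition on the exceptional periods. More generally, we treat semipositive normal bundles of any numerical dimension $k-1$, for classes that extend as K\"ahler classes to a modification of the compactification. The metric has volume growth of order $2k/(k+1)$ and is determined by its class, its volume form, and the order of growth of its potential. The proof needs no model metric at infinity. It rests on an iteration over scales for the potential and on an approximation by compact manifolds with a lower Ricci bound.
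\end{abstract}

\tableofcontents

\section{Introduction}\label{intro}

By Yau's theorem \cite{Yau}, each K\"ahler class on a compact manifold with trivial canonical bundle contains exactly one Ricci-flat metric. The first noncompact counterpart is due to Tian and Yau \cite{TY}, who found a complete Ricci-flat K\"ahler metric on the complement of a smooth anti-canonical divisor in a Fano manifold. Their method, refined by Hein \cite{Hein}, starts from an accurate model of the end and corrects it by solving a complex Monge--Amp\`ere equation.

The available models depend on the normal bundle of the divisor. For an ample normal bundle one has the Calabi ansatz. This case was studied further by Hein--Sun--Viaclovsky--Zhang \cite{HSVZ}, and Chen \cite{Chen} proved existence in every K\"ahler class in dimension at least three, with uniqueness among polynomially close metrics. For a trivial or numerically trivial normal bundle the model is a cylinder; see Haskins--Hein--Nordstr\"om \cite{HHN} and Chen--Wei \cite{CW}. Santoro \cite{San} considered semi-ample divisors under further assumptions. In a different direction, Collins--Li \cite{CL} and Li--Liu \cite{LL} treated normal crossing divisors with ample components.

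The work closest to ours is that of Song \cite{Song}, on K3 divisors in threefolds with nef and big normal bundle. Song builds a model by gluing ALE spaces to an expanding K3 orbifold. The result is a complete Ricci-flat metric in each K\"ahler class whose \emph{exceptional periods} are positive. These are the degrees of the class on the curves of the divisor that are orthogonal to the normal bundle. Both restrictions come from the model: the periods are areas of curves in the ALE spaces, and in higher dimensions the contracted divisor need not be an orbifold. In this paper we remove both, and we also drop bigness.

More precisely, let $\Mb$ be a connected compact K\"ahler manifold of dimension $n\geq2$, and let $D\in|-K_{\Mb}|$ be smooth and connected. Put $M=\Mb\setminus D$ and $L=\mathcal{O}_{\Mb}(D)|_D$. Let $\Omega_M$ be any meromorphic volume form with divisor $-D$, and let $S$ be a defining section of $D$. Using a Hermitian metric on $\mathcal{O}_{\Mb}(D)$, set
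\begin{equation}
\mu=\sqrt{-1}^{\,n^2}\Omega_M\wedge\overline{\Omega}_M,\qquad\tau=-\log|S|^2.
\end{equation}
Our first result is the following.

\begin{theorem}\label{thmA}
Suppose that $n\geq3$ and that $L$ is nef and big. Then every K\"ahler class $\mathfrak{c}\in H^2(M,\R)$ contains a complete Ricci-flat K\"ahler metric $\omega$ with $\omega^n=\mu$.
\end{theorem}

This is new for $n=3$ as well. Let $\Mb$ be a small resolution of the quadric threefold with one node, and let $D$ be the preimage of a general cubic section through the node. Then $M$ is affine, so the zero class is K\"ahler, but its exceptional period vanishes.

Theorem \ref{thmA} follows from a more general statement, which concerns the following classes.

\begin{definition}\label{cpt}
A class $\mathfrak{c}\in H^2(M,\R)$ is \emph{compactifiable} if there are a compact K\"ahler manifold $(Y,\kappa)$ and a modification $\pi\colon Y\to\Mb$, biholomorphic over $M$, such that $\mathfrak{c}=[\kappa|_M]$.
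\end{definition}

Restrictions of K\"ahler classes of $\Mb$ are compactifiable. If $\Mb$ is projective and $-K_{\Mb}$ is semi-ample, so is every K\"ahler class on $M$ that comes from an $\R$-divisor on $\Mb$ (Proposition \ref{classes}).

\begin{theorem}\label{thmB}
Suppose that $c_1(L)$ contains a smooth semipositive form. Let $k\in\{1,\ldots,n\}$ be the largest integer with $c_1(L)^{k-1}\neq0$ in real cohomology, and put $\gamma=1+1/k$. Let $\mathfrak{c}=[\kappa|_M]$ be compactifiable. Then there is a K\"ahler metric $\omega=\kappa+\ddb\varphi$ on $M$ with the following properties.
\begin{enumerate}
\item $\omega$ is complete and $\omega^n=\mu$. In particular, $\omega$ is Ricci-flat.
\item At infinity, $\varphi/\tau^\gamma$ tends to the positive constant $F(1)$ defined in \eqref{F}.
\item The distance from a base point is comparable to $\tau^{\gamma/2}$ at infinity, and the balls of large radius $R$ about that point have volume comparable to $R^{2k/(k+1)}$.
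\item If $\omega'=\kappa+\ddb\varphi'$ is a K\"ahler metric on $M$ with $(\omega')^n=\mu$ and $C^{-1}\tau^\gamma\leq\varphi'\leq C\tau^\gamma$ outside a compact set, then $\omega'=\omega$.
\end{enumerate}
\end{theorem}

The cases $k=n$ and $k=1$ give the volume growth of the Tian--Yau and of the cylindrical metrics. For an intermediate case, let $\Mb\subset\mathbb{P}^2\times\mathbb{P}^2$ be a smooth hypersurface of bidegree $(3,1)$, and let $D$ be the preimage of a general conic in the second factor. Then $k=2$, and the volume growth is of order $4/3$. No hypothesis on the singular fibers of the elliptic fibration is needed. By (4), the metrics of \cite{Song} are among those of Theorem \ref{thmB}.

\begin{remark}\label{nef}
A nef bundle $L$ is semipositive if it is big, by the base-point-free theorem. The same holds whenever $n\leq3$, since $D$ is then a torus or a K3 surface. The recent preprint \cite{OAI} asserts in particular that a nef line bundle on a compact K\"ahler manifold with trivial canonical bundle is numerically semi-ample. Granting this, Theorem \ref{thmB} holds for all nef $L$ in all dimensions. None of our proofs uses \cite{OAI}.
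\end{remark}

Some positivity is necessary. If $L$ is not pseudoeffective, no metric $\kappa+\ddb\varphi$ on $M$ is complete and Ricci-flat (Proposition \ref{obs}). Thus the hypothesis on $L$ in Theorem \ref{thmB} is sharp for $n=2$. For $n\geq3$ we do not decide the case where $L$ is pseudoeffective but not nef. We also do not obtain pointwise asymptotics for the metric tensor, which the model constructions provide when they apply.

We now describe the proof. We solve Monge--Amp\`ere equations on $Y$ whose right-hand sides equal $\mu$ on larger and larger sets. At the scale $\tau\approx s$, a solution of size $s^\gamma$ is close in measure to a convex function of $\tau$. The comparison principle determines the slope of this function, because the mass enclosed by a level set of $\tau$ is approximately an intersection number depending only on the slope. This estimate reproduces its own hypotheses at a smaller scale, so it can be iterated down to a fixed compact set. The degeneration of the Ricci-flat metrics on $D$ never enters. To prove completeness, we approximate the limit by smooth metrics on $Y$ with a uniform lower Ricci bound and apply the Li--Yau Harnack inequality to a difference of potentials.

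Several of these ideas have precedents. Y.~Li \cite{Li} compared K\"ahler potentials with convex functions, and passed from estimates in measure to uniform ones, for degenerating Calabi--Yau hypersurfaces. Iteration of potential estimates over scales appears in Chiu--Sz\'ekelyhidi \cite{CS}. It is used to construct complete metrics by Li--Liu \cite{LL} and by J.~Liu \cite{Liu}. The latter treats Euclidean volume growth and, as we do, solves equations on a compactification with the help of the estimate of Di Nezza--Guedj--Guenancia \cite{DGG}. Approximation by smooth metrics with a lower Ricci bound is familiar from conical K\"ahler--Einstein metrics \cite{CDS,Tian15}.

The paper is organized as follows. Section \ref{s2} constructs test functions and identifies the compactifiable classes we need. Section \ref{s3} proves two estimates at a single scale. Section \ref{s4} carries out the iteration and solves the equation. Section \ref{s5} proves completeness. Section \ref{s6} describes the large-scale geometry, proves uniqueness, and concludes.

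We write $\Delta_\omega u=\tr_\omega\ddb u$ and $M_s=\{\tau\leq s\}$. A function $u$ is $\kappa$-psh if $\kappa+\ddb u\geq0$, and then $\MA(u)=(\kappa+\ddb u)^n$. The letters $C$ and $c$ denote large and small positive constants that may change from line to line. Averages $\fint$ are taken with respect to $\mu$.

\section{Test functions and cohomology classes}\label{s2}

This section constructs the functions that take the place of a model metric. They are approximately piecewise linear in $\tau$, and their Monge--Amp\`ere mass is known. We then reduce Theorem \ref{thmA} to Theorem \ref{thmB}.

\subsection{The geometry near the divisor}

Assume the hypotheses of Theorem \ref{thmB}. Fix a K\"ahler form $\omega_0$ on $\Mb$. Changing the Hermitian metric changes $\tau$ by a bounded function, so we may assume that $\tau\geq1$ and that the curvature $\alpha\in2\pi c_1(\Mb)$ satisfies $\alpha|_D\geq0$. On $M$ we have $\ddb\tau=\alpha$. We omit $\pi^*$ from the notation, so that $\omega_0\leq C\kappa$ on $Y$.

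Write $\mu=e^f\kappa^n$ on $M$. The form $e^{-\tau}\mu$ is a smooth positive volume form on $\Mb$, and the Jacobian of $\pi$ vanishes only over $D$. Therefore, with norms taken with respect to $\kappa$,
\begin{equation}\label{f}
-C\tau\leq f\leq\tau+C,\qquad|df|+|d\tau|\leq e^{C\tau},\qquad\ddb f=\Ric(\kappa).
\end{equation}
Write $\pi_*\kappa=\theta+\ddb\psi$ with $\theta$ smooth on $\Mb$. The current $\pi^*\pi_*\kappa-\kappa$ is a linear combination of divisors lying over $D$. The Poincar\'e--Lelong formula gives
\begin{equation}\label{psi}
\kappa=\theta+\ddb\psi\ \text{ on }M,\qquad|\psi|\leq C\tau.
\end{equation}

Let $(z,w)$ be local coordinates on $\Mb$ with $D=\{w=0\}$, so that $\tau+\log|w|^2$ is smooth. Integrating in these coordinates, with $\Omega_D$ the residue of $\Omega_M$, we find
\begin{equation}\label{vol}
\mu(M_s)=as+O(1),\qquad a=2\pi\int_D\sqrt{-1}^{\,(n-1)^2}\Omega_D\wedge\overline{\Omega}_D.
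\end{equation}
A tubular neighborhood in which $|S|$ is the fiber norm identifies the end of $M$ with a cylinder $\Sigma\times[\sigma_0,\infty)$. Here $\Sigma$ is the unit circle bundle of $L$, which is connected, and the second coordinate is $\tau$. On the end, the Hermitian metric
\begin{equation}
\hat{\omega}=\omega_0+\dtau
\end{equation}
is uniformly equivalent to a product metric, and to the Euclidean metric in the coordinates $(z,\log w)$. The measure $\mu$ is uniformly equivalent to the product measure and to $\dtau\wedge\omega_0^{n-1}$. Also $|\partial_\tau|_{\omega_0}\leq Ce^{-\tau/2}$.

\subsection{Test functions}

Put $V(t)=\int_Y(\kappa+t\alpha)^n$. For $j\geq1$,
\[
\int_Y\alpha^j\wedge\kappa^{n-j}=2\pi\int_{\pi^*D}\alpha^{j-1}\wedge\kappa^{n-j}.
\]
On each component of $\pi^*D$, the form $\alpha$ is pulled back from $\alpha|_D\geq0$. The $k$-th power of $\alpha|_D$ is positive and cohomologous to zero, so it vanishes, whereas the $(k-1)$-th power does not vanish identically. Hence $V$ is a polynomial with nonnegative coefficients, and
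\begin{equation}\label{V}
V(t)=bt^k+O(t^{k-1}),\qquad b=\binom{n}{k}\int_Y\alpha^k\wedge\kappa^{n-k}>0.
\end{equation}
We define the profile of the potential by
\begin{equation}\label{F}
F(s)=\frac{k}{k+1}c_*s^\gamma,\qquad c_*=(a/b)^{1/k},
\end{equation}
so that $bF'(s)^k=as$.

\begin{lemma}\label{test}
There is a constant $C_1\geq1$ with the following property. Put $\ell(t)=2\log t+C_1$. For $t\geq1$ and $\sigma\geq\ell(t)$, there is a smooth function $v=v_{t,\sigma}\geq0$ on $M$ such that:
\begin{enumerate}
\item $v=0$ on $M_\sigma$, $|v-t(\tau-\sigma)_+|\leq2$, and $v-t\tau$ extends smoothly to $Y$;
\item $\ddb v\geq-\frac14\kappa$;
\item $\int_M\MA(v)=V(t)$, and $\int_{\{\tau\geq s\}}\MA(v)\leq Ct^{2n}e^{-s/C}$ for $s\geq\sigma+3$.
\end{enumerate}
In particular, $[\kappa+t\alpha]$ is a K\"ahler class on $Y$.
\end{lemma}

\begin{proof}
Let $\xi$ be a $(1,0)$-vector near $D$. Since $\alpha|_D\geq0$, we have
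\[
\alpha(\xi,\bar{\xi})\geq-C\big(|w||\xi|_{\omega_0}^2+|\xi|_{\omega_0}|dw(\xi)|\big).
\]
Moreover, $|dw(\xi)|\leq C|w|(|\partial\tau(\xi)|+|\xi|_{\omega_0})$. By the Cauchy--Schwarz inequality, there is a constant $K$ independent of $t$ such that
\[
t\alpha\geq-\big(Ct|S|+\tfrac18\big)\kappa-Kt^2|S|^2\dtau\quad\text{on }M.
\]
Let $e(\tau)=t\tau+Kt^2e^{-\tau}$. Since $\ddb e^{-\tau}=|S|^2(\dtau-\alpha)$,
\[
\ddb e(\tau)\geq-\big(Ct|S|+\tfrac18+Ct^2|S|^2\big)\kappa.
\]
If $C_1$ is large, then on $\{\tau\geq\ell(t)\}$ the right-hand side is at least $-\frac14\kappa$, and $Kt^2e^{-\tau}\leq1$.

Choose a smooth convex function $\chi$ with $\chi(x)=0$ for $x\leq0$ and $\chi(x)=x-1$ for $x\geq2$. Set $v=\chi(e(\tau)-e(\sigma))$ on $\{\tau\geq\sigma\}$ and $v=0$ on $M_\sigma$. This gives (1) and (2). The form $\kappa+\ddb v$ extends to a K\"ahler form on $Y$ in the class $[\kappa+t\alpha]$, so its mass is $V(t)$. On $\{\tau\geq\sigma+3\}$ it equals $\kappa+t\alpha+Kt^2\ddb|S|^2\leq Ct^2\kappa$. As a small negative power of $|S|$ is integrable on $Y$, (3) follows.
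\end{proof}

\subsection{Compactifiable classes}

The next proposition explains why no condition on periods is needed. A class that is K\"ahler only on $M$ extends as a K\"ahler class once we blow up along subvarieties of $D$.

\begin{proposition}\label{classes}
\begin{enumerate}
\item Suppose that $\Mb$ is projective and $-K_{\Mb}$ is semi-ample. A K\"ahler class on $M$ that is the restriction of a class $\xi\in N^1(\Mb)_\R$ is compactifiable.
\item Suppose that $n\geq3$ and that $L$ is nef and big. Then $c_1(L)$ contains a smooth semipositive form, and every K\"ahler class on $M$ is compactifiable.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $\phi\colon\Mb\to W$ be the morphism defined by a free multiple of $D$. This multiple is the pullback of a hyperplane section, so a fiber $X$ that meets $M$ lies in $M$. Fix an ample divisor $A$. Along the compact set $X$, a K\"ahler form in the given class dominates a positive multiple of a K\"ahler form in $c_1(A)$. Thus $\xi-2\epsilon A$ is nef on $X$ for some $\epsilon>0$. A $\mathbb{Q}$-divisor $G$ close to $\xi-\epsilon A$ is then ample on $X$, and $\xi-G$ is ample on $\Mb$.

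By \cite[Theorem 1.2.17]{Laz}, $G$ is $\phi$-ample over a Zariski neighborhood of $\phi(X)$. By Serre's theorem on $W$, the stable base locus of $G+tD$ misses $X$ for large rational $t$. Hence the augmented base locus $\mathbf{B}_+(\xi+tD)$ \cite{ELMNP} misses $X$. These loci are Zariski closed and decrease with $t$, so they stabilize. Therefore $\mathbf{B}_+(\xi+tD)\subset D$ for some $t$.

Write $\xi+tD=A'+G'$, where $A'$ is an ample real class and $G'$ is a $\mathbb{Q}$-divisor with stable base locus in $D$. Principalize the base ideal of a sufficiently divisible multiple of $G'$ by blow-ups $\pi\colon Y\to\Mb$ with smooth centers over $D$. Modulo divisors supported over $D$, the class $\pi^*G'$ is semi-ample and $\pi^*A'$ is ample. The sum of these two classes is an ample class on $Y$ whose restriction to $M$ is $\xi|_M$.

(2) The manifold $D$ is K\"ahler and Moishezon, hence projective, and $L$ is semi-ample by the base-point-free theorem. So $c_1(L)$ contains a semipositive form. Lemma \ref{test} with $Y=\Mb$ shows that $-K_{\Mb}$ is nef. We continue as in \cite[Section 3.1]{Song}. Since $(-K_{\Mb})^n=L^{n-1}>0$, the bundle $-K_{\Mb}$ is big \cite{DP}. Thus $\Mb$ is projective and $-K_{\Mb}$ is semi-ample.

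The Kawamata--Viehweg theorem gives $H^q(\Mb,\mathcal{O})=0$ for $q>0$, so $H^2(\Mb,\R)=N^1(\Mb)_\R$. Since $n\geq3$, Serre duality gives $H^2(\Mb,K_{\Mb})=0$, and hence $H^1(D,\mathcal{O}_D)=0$. By the Gysin sequence, $H^2(\Mb,\R)\to H^2(M,\R)$ is onto. Now apply (1).
\end{proof}

\section{Estimates at a single scale}\label{s3}

We need two facts about functions on $M_s$. The first solves a Monge--Amp\`ere equation with an error of order $ts$, where $t$ is the slope. The second says that a bounded, almost plurisubharmonic function is nearly a convex function of $\tau$.

We will use the Bedford--Taylor comparison principle \cite{BT} in the following form. If $G\Subset M$ is open, $u$ and $v$ are continuous and $\kappa$-psh, and $v<u$ on $\partial G$, then
\begin{equation}\label{comp}
\int_{G\cap\{u<v\}}\MA(v)\leq\int_{G\cap\{u<v\}}\MA(u).
\end{equation}

\subsection{The uniform estimate}

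The following form of Ko{\l}odziej's estimate \cite{Kol} is a special case of \cite[Theorem A]{DGG}. Its constant does not depend on the volume of the class, which is what allows $k<n$.

\begin{theorem}\label{dgg}
Let $(Y,\eta)$ be a compact K\"ahler $n$-fold and let $\nu$ be a probability measure on $Y$. Suppose that there are $\epsilon,A>0$ such that $\int e^{-\epsilon u}d\nu\leq A$ for every $\eta$-psh function $u$ with $\sup u=0$. Then the $\eta$-psh solution of $(\eta+\ddb u)^n=(\int_Y\eta^n)\nu$ with $\sup u=0$ satisfies $u\geq-C(n,\epsilon,A)$.
\end{theorem}

\begin{lemma}\label{aux}
Let $t\geq1$ and $s\geq\ell(t)$, and let $\nu\leq e^{2s}\kappa^n$ be a probability measure on $Y$. There is a continuous $\kappa$-psh function $\rho$ on $M$ with
\[
\MA(\rho)=V(t)\nu,\qquad|\rho-t\tau|\leq C_0ts,
\]
where $C_0$ is independent of $t,s,\nu$. If $\nu$ is a smooth positive volume form, then $\rho-t\tau$ is smooth on $Y$ and $\kappa+\ddb\rho$ extends to a K\"ahler form on $Y$.
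\end{lemma}

\begin{proof}
Let $v=v_{t,s}$ and $\eta=(\kappa+\ddb v)/(ts)$. This is a K\"ahler form on $Y$, and $|v-t\tau|\leq3ts$. Suppose that $u$ is $\eta$-psh with $\sup u=0$. The function $u'=su+(v-t\tau)/t$ is $(\kappa/t+\alpha)$-psh, hence $C\kappa$-psh, and $|u'-su|\leq3s$. By Tian's integrability theorem \cite{Tian87}, $\int e^{-\epsilon(u'-\sup u')}\kappa^n\leq C$ for a fixed $\epsilon>0$. Thus $\int e^{-\epsilon su}\kappa^n\leq Ce^{6\epsilon s}$, and Jensen's inequality gives
\[
\int e^{-\epsilon u}d\nu\leq\Big(\int e^{-\epsilon su}d\nu\Big)^{1/s}\leq\big(Ce^{(2+6\epsilon)s}\big)^{1/s}\leq C.
\]
Take $\rho=v+tsu$, where $u$ is now the solution in Theorem \ref{dgg}. It is continuous by \cite{Kol}, and the last assertion is Yau's theorem.
\end{proof}

\subsection{Convex limits}

\begin{lemma}\label{convex}
Let $s_j\to\infty$, and let $u_j$ be uniformly bounded smooth functions on $M_{s_j}$ with $\ddb u_j\geq-\epsilon_j\omega_0$, where $\epsilon_j\geq0$ and $\epsilon_js_j\to0$. After passing to a subsequence, there is a continuous, convex, nondecreasing function $g$ on $[0,1]$ such that
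\begin{gather}
\limsup_{j\to\infty}\ \max_{M_{xs_j}}\big(u_j-g(\tau/s_j)\big)\leq0\quad\text{for every }x\in(0,1),\label{upper}\\
\lim_{j\to\infty}\fint_{M_{s_j}}|u_j-g(\tau/s_j)|=0.\label{mean}
\end{gather}
\end{lemma}

\begin{proof}
Since $\int\alpha\wedge\omega_0^{n-1}>0$, there is a smooth function $\phi_0$ on $\Mb$ for which $\Delta_{\omega_0}(\tau+\phi_0)$ is a positive constant on $M$. Add $C\epsilon_j(\tau+\phi_0)$ to $u_j$. This changes $u_j$ by $o(1)$ and $\epsilon_j$ by a bounded factor, and it makes $u_j$ subharmonic for $\omega_0$. Then $m_j(\sigma)=\max_{M_\sigma}u_j$ is attained on $\{\tau=\sigma\}$.

Near $D$ we have $\Delta_{\omega_0}|S|^2\geq c$. So for a large constant $K$, the function $\tau-Ke^{-\tau}$ is superharmonic on the end. By the maximum principle, $m_j(\sigma)$ is a convex function of $\sigma-Ke^{-\sigma}$ for $\sigma_0\leq\sigma\leq s_j$, after enlarging $\sigma_0$. A subsequence of the functions $m_j(xs_j)$ therefore converges, locally uniformly in $x\in(0,1)$, to a bounded convex nondecreasing function $g$. Extend $g$ to $[0,1]$ by continuity. Since $u_j\leq m_j(\max(\tau,\delta s_j))$ for every $\delta\in(0,1)$, we obtain \eqref{upper}.

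For $\sigma_0+1\leq\sigma\leq s_j-3$, consider the slab $A_\sigma=\{\sigma\leq\tau\leq\sigma+1\}$ and the function $v=m_j(\sigma+3)-u_j$. It is nonnegative on $M_{\sigma+3}$, and $\ddb v\leq C\epsilon_j\hat{\omega}$. Fix a small $r>0$. The mean value inequality in the coordinates $(z,\log w)$ gives
\[
\int_{B_{\hat{\omega}}(x,2r)}v\,\mu\leq C(v(x)+\epsilon_j)
\]
for all $x$ within distance $r$ of $A_\sigma$. In particular, each ball of radius $r/2$ inside $B_{\hat{\omega}}(x,2r)$ contains a point where $v\leq C(v(x)+\epsilon_j)$. The slabs are uniformly bi-Lipschitz to $\Sigma\times[0,1]$, which is compact and connected. Starting from a point where $u_j=m_j(\sigma)$ and using a bounded number of balls, we get
\[
\int_{A_\sigma}(m_j(\sigma+3)-u_j)\,\mu\leq C\big(m_j(\sigma+3)-m_j(\sigma)+\epsilon_j\big).
\]
Sum over integers $\sigma$. The right-hand side telescopes, so $\int_{M_{s_j}}(m_j(\tau)-u_j)\mu\leq C$. The integrand is nonnegative, and \eqref{mean} follows from \eqref{vol}.
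\end{proof}

\section{Iteration over scales}\label{s4}

We now show that rough control of a solution at one scale forces it to be close to $F(\tau)$ at a smaller scale. Closeness to $F(\tau)$ in turn implies the rough control. Iterating gives bounds on compact sets for a sequence of solutions on $Y$.

\subsection{One step}

\begin{proposition}\label{step}
Let $A,\lambda>0$ and $0<\beta<1$, and put $\vartheta=\frac12\min(\beta,(\lambda/c_*)^k)$. For every $\epsilon>0$ there is $s_0$ with the following property. Let $s\geq s_0$, and let $\varphi$ be a smooth $\kappa$-psh function on $M$ such that
\begin{enumerate}
\item[(i)] $\MA(\varphi)\leq\mu$ on $M_s$, with equality on $M_{\beta s}$;
\item[(ii)] $\osc_{M_s}\varphi\leq As^\gamma$;
\item[(iii)] $\min_{\{\tau=s\}}\varphi\geq\max_{M_{\beta s}}\varphi+\lambda s^\gamma$.
\end{enumerate}
Then, after adding a constant to $\varphi$,
\begin{equation}\label{stepconc}
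|\varphi-F(\tau)|\leq\epsilon s^\gamma\ \text{ on }M_{\vartheta s},\qquad\varphi\geq F(\vartheta s)-\epsilon s^\gamma\ \text{ on }M_s\setminus M_{\vartheta s}.
\end{equation}
\end{proposition}

\begin{proof}
It suffices to show that every sequence of such functions with $s\to\infty$ has a subsequence along which \eqref{stepconc} holds. We drop the index and write
\[
t=s^{1/k},\qquad h=st=s^\gamma,\qquad y=\tau/s.
\]
Normalize $\varphi$ so that $|\varphi|\leq Ah$ on $M_s$. By \eqref{psi}, Lemma \ref{convex} applies to $(\varphi+\psi)/h$, and $\psi=o(h)$ on $M_s$. Thus \eqref{upper} and \eqref{mean} hold for $\varphi/h$ and some $g$. Subtracting a constant, we may assume $g(0)=0$. Then (iii) and \eqref{mean} give
\begin{equation}\label{bdry}
\varphi/h\geq\lambda-o(1)\quad\text{on }\{y=1\}.
\end{equation}

Given $p>0$, $x\in[0,1)$ and $d\in\R$, we call $v=dh+v_{pt,\sigma}$, with $\sigma=\max(xs,\ell(pt))$, the \emph{test function} for $d+p(y-x)_+$. By Lemma \ref{test} and \eqref{V}, $v/h=d+p(y-x)_++o(1)$ uniformly. The total mass of $\MA(v)$ is $(bp^k+o(1))s$. For each $x'>x$, all but $o(s)$ of this mass lies in $\{y\leq x'\}$.

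\emph{Step 1: $g'(x)\geq c_*x^{1/k}$ at every point $x\in(0,\beta)$ where $g$ is differentiable.}

Let $p>g'(x)$. Choose $x'\in(x,\beta)$ close to $x$, and then $\delta>0$ small, so that the affine function $l(y)=g(x)-\delta+p(y-x)$ satisfies $l(x')>g(x')$. By convexity, $l\leq g-\delta$ on $[0,x]$. Let $v$ be the test function for $l$. By \eqref{upper}, $\varphi<v$ on $\{y=x'\}$. By \eqref{mean}, $v<\varphi$ on $\{y\leq x\}$ outside a set of measure $o(s)$. The comparison principle on $\{y<x'\}$ gives
\[
(ax-o(1))s\leq\int_M\MA(v)=(bp^k+o(1))s.
\]
Hence $p\geq c_*x^{1/k}$.

\emph{Step 2: for $0<p<\lambda$, let $l_p$ be the largest affine function of slope $p$ below $g$ on $[0,1]$. Then}
\begin{equation}\label{lower}
\varphi/h\geq l_p(y)-o(1)\quad\text{on }M_s.
\end{equation}

Fix $\delta>0$ and let $v$ be the test function for $l_p-\delta$. Since $l_p(0)\leq0$, we have $l_p(1)\leq p<\lambda$. So $v<\varphi$ on $\{y=1\}$ by \eqref{bdry}. By \eqref{mean}, the set $M_s\cap\{\varphi<v\}$ is contained in a Borel set $U\subset M_s$ with $1\leq\mu(U)=o(s)$.

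Apply Lemma \ref{aux} to $\nu=1_U\mu/\mu(U)$, which is allowed by \eqref{f}. Both $\rho$ and $v$ are $O(h)$ on $M_s$, so after subtracting a constant from $\rho$ we have $v-Ch\leq\rho\leq v$ there. Put
\[
\delta_1=\big(2\mu(U)/V(t)\big)^{1/n}=o(1),\qquad\tilde{v}=(1-\delta_1)v+\delta_1\rho.
\]
Then $\tilde{v}\leq v$ on $M_s$ and $\MA(\tilde{v})\geq2\mu$ on $U$. The open set $W=\{y<1\}\cap\{\varphi<\tilde{v}\}$ lies in $U$, so \eqref{comp} and (i) give $2\mu(W)\leq\mu(W)$. Thus $W$ is empty, and $\varphi\geq v-o(h)$ on $M_s$. As $\delta$ is arbitrary, \eqref{lower} follows.

\emph{Step 3: $g'(x)\leq c_*x^{1/k}$ at every point $x\in(0,2\vartheta)$ where $g$ is differentiable.}

Suppose not. Since $c_*x^{1/k}<\lambda$, we can choose $q,p$ with
\[
c_*x^{1/k}<q<p<\min(g'(x),\lambda).
\]
The line $l_p$ touches $g$ at a point $x_p\leq x$. For small $\delta>0$, let $v$ be the test function for $g(x_p)+\delta+q(y-x_p)_+$. At $y=1$ this function is at most $l_p(1)+\delta<\lambda$, so $v<\varphi$ on $\{y=1\}$. By \eqref{upper}, the set $\{y<1\}\cap\{\varphi<v\}$ contains $\{y\leq x'\}$ for some fixed $x'>x_p$. By \eqref{lower}, it is contained in $\{y\leq x_p+2\delta/(p-q)\}$. The comparison principle and (i) give
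\[
bq^k\leq a\Big(x_p+\frac{2\delta}{p-q}\Big).
\]
Letting $\delta\to0$ yields $q\leq c_*x^{1/k}$, a contradiction.

Steps 1 and 3 show that $g=F$ on $[0,2\vartheta]$. Note that $F(\tau)=hF(y)$. The upper bound in \eqref{stepconc} is now \eqref{upper}. For $0<x\leq\vartheta$, the tangent line to $F$ at $x$ is $l_p$ with $p=F'(x)<\lambda$. Finitely many of these lines approximate $F$ uniformly on $[0,\vartheta]$, and the one at $\vartheta$ is at least $F(\vartheta)$ on $[\vartheta,1]$. Both lower bounds therefore follow from \eqref{lower}.
\end{proof}

\subsection{Solving the equation}

\begin{definition}\label{adm}
An \emph{admissible solution} is a smooth function $\varphi$ on $M$ such that $\omega=\kappa+\ddb\varphi$ is K\"ahler, $\omega^n=\mu$, and $\varphi=F(\tau)+o(\tau^\gamma)$ at infinity.
\end{definition}

\begin{theorem}\label{exist}
An admissible solution exists.
\end{theorem}

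\begin{proof}
\emph{Step 1: the equations on $Y$.} Take a smooth function $0\leq\chi\leq1$ on $\R$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For large $R$, set
\[
f_R=\chi(\tau-R)f-(1-\chi(\tau-R))R\log R.
\]
By \eqref{f}, the volume form $\mu_R=e^{f_R}\kappa^n$ is smooth and positive on $Y$ away from $M_R$, equals $\mu$ on $M_R$, and is at most $Ce^R\kappa^n$. For each fixed $\Lambda$, we have $\mu_R\leq\mu$ on $M_{\Lambda R}$ once $R$ is large. Also
\begin{equation}\label{fR}
e^{f_R}+|\Delta_\kappa f_R|\leq e^{C\min(\tau,R)}.
\end{equation}
The mass of $\mu_R$ is $aR+O(1)$. Choose $T$ so that this mass equals $V(T)$; then $T=(c_*+o(1))R^{1/k}$. Lemma \ref{aux} gives a smooth $\varphi_R$ with
\[
\MA(\varphi_R)=\mu_R,\qquad|\varphi_R-T\tau|\leq C_0TR.
\]
With $\Lambda=4C_0+2$, it follows that
\begin{equation}\label{far}
\varphi_R\geq\max_{M_R}\varphi_R+\tfrac12\Lambda TR\quad\text{on }\{\tau\geq\Lambda R\}.
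\end{equation}
So Proposition \ref{step} applies with $s=\Lambda R$, $\beta=1/\Lambda$, and constants $A,\lambda$ independent of $R$. Put $s_1=\vartheta\Lambda R\leq R$ and
\[
O_R(s)=s^{-\gamma}\osc_{M_s}(\varphi_R-F(\tau)).
\]
We conclude that $O_R(s_1)\to0$ as $R\to\infty$.

\emph{Step 2: the iteration.} Let $\epsilon_0=\frac12(F(1)-F(\frac12))$. If $s\leq R$ and $O_R(s)\leq\epsilon_0$, then the hypotheses of Proposition \ref{step} hold at scale $s$ with $\beta=\frac12$, $\lambda=\epsilon_0$ and $A=F(1)+\epsilon_0$. Let $\vartheta_0$ be the corresponding ratio. For each $\epsilon\leq\epsilon_0$ there is thus a number $s_0(\epsilon)$, independent of $R$, such that
\[
s_0(\epsilon)\leq s\leq R\ \text{ and }\ O_R(s)\leq\epsilon_0\quad\Longrightarrow\quad O_R(\vartheta_0s)\leq\epsilon.
\]
For $R\geq R(\epsilon)$, induction gives $O_R(\vartheta_0^is_1)\leq\epsilon$ as long as $\vartheta_0^is_1\geq s_0(\epsilon)$. Fix $p_0\in M$ and renormalize so that $\varphi_R(p_0)=F(\tau(p_0))$. Then
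\begin{equation}\label{C0}
|\varphi_R-F(\tau)|\leq\vartheta_0^{-\gamma}\epsilon\tau^\gamma+C_\epsilon\quad\text{on }M_{s_1}.
\end{equation}
Outside $M_{s_1}$, the second part of \eqref{stepconc} and \eqref{far} give $\varphi_R\geq cR^\gamma$. Fixing one small $\epsilon$ in \eqref{C0}, we obtain
\begin{equation}\label{proper}
\varphi_R\geq c\min(\tau,R)^\gamma-C\quad\text{on }M.
\end{equation}

\emph{Step 3: the second-order estimate.} Write $\omega_R=\kappa+\ddb\varphi_R$. The Aubin--Yau inequality \cite{Aub,Yau} reads
\[
\Delta_{\omega_R}\log\tr_\kappa\omega_R\geq-\frac{|\Delta_\kappa f_R|+B}{\tr_\kappa\omega_R}-B\tr_{\omega_R}\kappa,
\]
where $B$ depends only on $\kappa$. The form $\omega_R$ is smooth on $Y$, and $\varphi_R\to+\infty$ along $Y\setminus M$. So $Q=\log\tr_\kappa\omega_R-(B+1)\varphi_R$ attains its maximum in $M$. At a maximum point,
\[
\tr_{\omega_R}\kappa\leq(B+1)n+\frac{|\Delta_\kappa f_R|+B}{\tr_\kappa\omega_R}.
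\]
Either $\tr_\kappa\omega_R\leq|\Delta_\kappa f_R|+B$ there, or $\tr_{\omega_R}\kappa\leq C$ and hence $\tr_\kappa\omega_R\leq Ce^{f_R}$. In both cases \eqref{fR} gives $\log\tr_\kappa\omega_R\leq C\min(\tau,R)$ at that point. Since $\gamma>1$, \eqref{proper} implies $Q\leq C$.

Together with \eqref{C0} and the equation, this makes $\omega_R$ uniformly equivalent to $\kappa$ on each compact subset of $M$. By the Evans--Krylov estimate \cite{Wang} and Schauder theory, a subsequence of $\varphi_R$ converges in $C^\infty_{\mathrm{loc}}(M)$. The limit is admissible by \eqref{C0}.
\end{proof}

\section{Completeness}\label{s5}

The second-order estimate above loses an exponential factor, so it does not give completeness. We use instead a Harnack inequality to bound $\varphi$ on metric balls. Such an inequality cannot be applied directly to a metric not yet known to be complete, so we first approximate by compact manifolds.

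Throughout this section, $\varphi$ is any admissible solution, normalized so that $\varphi\geq2$.

\subsection{Approximation with a lower Ricci bound}

\begin{lemma}\label{Psi}
There are smooth $\kappa$-psh functions $\Psi_j$ on $M$ and numbers $T_j\to\infty$ such that $\Psi_j-T_j\tau$ is smooth on $Y$, $\Psi_j\to\varphi$ in $C^\infty_{\mathrm{loc}}(M)$, and
\begin{equation}\label{Psib}
c\min(\tau^\gamma,T_j\tau)\leq\Psi_j\leq\varphi.
\end{equation}
\end{lemma}

\begin{proof}
Fix $0<\epsilon<c_*/(2k+2)$ and take $s$ large depending on $\epsilon$. Put $T=F'(s)$, and define $\sigma$ by $T(s-\sigma)=F(s)+\epsilon s^\gamma$. Then $s/(2k+2)\leq\sigma\leq s/2$. The function $v=v_{T,\sigma}$ satisfies $v>\varphi+1$ near $\{\tau=s\}$. By convexity of $F$, it also satisfies $v\leq F(\tau)+\epsilon s^\gamma+2$ on $M$.

Take a regularized maximum that lies between $\max$ and $\max+1$, and equals $\max$ when its arguments differ by at least $1$. Let $\widetilde{\Psi}$ be the regularized maximum of $\varphi$ and $v$ on $M_s$, and let $\widetilde{\Psi}=v$ outside. This function is smooth and $\kappa$-psh, and equals $\varphi$ on $M_\sigma$. Outside $M_\sigma$ we have $s^\gamma\leq CF(\tau)$, so $\widetilde{\Psi}\leq(1+C\epsilon)\varphi$ on $M$. Moreover, $\widetilde{\Psi}\geq\varphi\geq c\tau^\gamma$ on $M_s$ and $\widetilde{\Psi}\geq T\tau/4$ outside. Take $\Psi_j=\widetilde{\Psi}/(1+C\epsilon)$ along a sequence with $\epsilon\to0$ and $s\to\infty$.
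\end{proof}

\begin{proposition}\label{approx}
There are a constant $N$ and K\"ahler metrics $\omega_j$ on $Y$ with $\Ric(\omega_j)\geq-N\omega_j$, such that $\omega_j=\kappa+\ddb\varphi_j$ on $M$, $\varphi_j\to\varphi$ in $C^\infty_{\mathrm{loc}}(M)$, and
\begin{equation}\label{phij}
\tfrac12\Psi_j-C\leq\varphi_j\leq\varphi.
\end{equation}
\end{proposition}

\begin{proof}
Choose $N\geq1$ with $\Ric(\kappa)\leq\frac{N}{2}\kappa$. The form $\eta_j=\kappa+\ddb\Psi_j-\frac1N\Ric(\kappa)$ extends smoothly to $Y$, and its class is K\"ahler by Lemma \ref{test}(2). The Aubin--Yau theorem gives a smooth function $u_j$ on $Y$ such that
\[
\omega_j=\eta_j+\ddb u_j>0,\qquad\omega_j^n=e^{Nu_j}\kappa^n.
\]
Put $\varphi_j=\Psi_j-f/N+u_j$. By \eqref{f}, on $M$ we have
\begin{equation}\label{twist}
\omega_j=\kappa+\ddb\varphi_j,\qquad\omega_j^n=e^{N(\varphi_j-\Psi_j)}\mu.
\end{equation}
Thus $\Ric(\omega_j)=-N\omega_j+N(\kappa+\ddb\Psi_j)\geq-N\omega_j$ on $M$, and by continuity on $Y$.

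Since $\varphi_j=O(\tau)$ for each $j$, the function $\varphi_j-\varphi$ attains its maximum in $M$. There $\omega_j^n\leq\mu$, so $\varphi_j\leq\Psi_j\leq\varphi$ at that point. Hence $\varphi_j\leq\varphi$ everywhere.

Fix $0<\delta<1$. For large $j$, \eqref{f} and \eqref{Psib} show that $\delta\Psi_j-f/N$ tends to $+\infty$ at infinity and is bounded below independently of $j$. So
\[
\varphi_j-(1-\delta)\Psi_j=\delta\Psi_j-f/N+u_j
\]
attains its minimum in $M$. There $\omega_j\geq\delta\kappa$, so $Nu_j\geq n\log\delta$. It follows that
\begin{equation}\label{delta}
\varphi_j\geq(1-\delta)\Psi_j-C_\delta\quad\text{for }j\geq j(\delta).
\end{equation}
This proves \eqref{phij}, after discarding finitely many indices.

The Chern--Lu inequality \cite{Lu} gives $\Delta_{\omega_j}\log\tr_{\omega_j}\kappa\geq-N-B\tr_{\omega_j}\kappa$, with $B$ depending only on $\kappa$. At a maximum point of $\log\tr_{\omega_j}\kappa-(B+1)\varphi_j$, which lies in $M$, we get $\tr_{\omega_j}\kappa\leq N+(B+1)n$. Since $\varphi_j\geq-C$, we conclude that $\tr_{\omega_j}\kappa\leq Ce^{(B+1)\varphi_j}$ on $M$. By \eqref{twist} and the Evans--Krylov and Schauder estimates, the sequence $\varphi_j$ is precompact in $C^\infty_{\mathrm{loc}}(M)$.

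Let $\varphi_\infty\leq\varphi$ be a limit. It satisfies $\MA(\varphi_\infty)=e^{N(\varphi_\infty-\varphi)}\mu$. By \eqref{delta} with $\delta/2$ in place of $\delta$, the function $\varphi_\infty-(1-\delta)\varphi$ attains its minimum. There $\MA(\varphi_\infty)\geq(1-\delta)^n\mu$, so $\varphi_\infty-\varphi\geq\frac{n}{N}\log(1-\delta)$ at that point. As $\varphi\geq0$, we get
\[
\varphi_\infty-(1-\delta)\varphi\geq\tfrac{n}{N}\log(1-\delta)\quad\text{on }M.
\]
Letting $\delta\to0$ shows that $\varphi_\infty=\varphi$.
\end{proof}

\subsection{The heat kernel argument}

Let $P_t$ be the heat semigroup of $\Delta_{\omega_j}$ on $Y$. By the Li--Yau Harnack inequality \cite{LY}, every continuous function $u\geq0$ satisfies
\begin{equation}\label{LY}
P_1u(x)\leq C(n,N,r)P_2u(x')\quad\text{if }d_{\omega_j}(x,x')\leq r.
\end{equation}

\begin{theorem}\label{complete}
The metric $\omega$ defined by an admissible solution is complete.
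\end{theorem}

\begin{proof}
Fix $r>0$. We bound $s=\tau(x)$ for all $x$ with $d_\omega(p_0,x)<r$. This suffices, since the sets $M_s$ are compact. We may assume that $s$ is large, so that $\varphi(x)\leq2F(s)$. Below, $j$ is large depending on $x$; in particular $d_{\omega_j}(p_0,x)<r$.

Put $\Phi_j=\varphi_j+C$, with $C$ chosen so that $\Phi_j\geq\frac12\Psi_j+1$. Then $\Delta_{\omega_j}\Phi_j\leq n$ on $M$, and $\Phi_j\to+\infty$ along $Y\setminus M$. For each constant $K$, the function $\min(\Phi_j,K)$ is therefore a continuous weak supersolution of $\Delta_{\omega_j}u=n$ on all of $Y$. Letting $K\to\infty$ gives
\begin{equation}\label{super}
P_2\Phi_j(p_0)\leq\Phi_j(p_0)+2n\leq C.
\end{equation}

Let $t=8F(s)/s$, $v=v_{t,s/2}$ and $u=(v-\varphi_j)_+$. Since $T_j\to\infty$, the function $u$ vanishes near $Y\setminus M$. Since $v$ is $\kappa$-psh, $\Delta_{\omega_j}u\geq-n$ weakly on $Y$. The function $v$ vanishes on $M_{s/2}$ and is at most $t\tau+2$, so \eqref{Psib} gives $v\leq C\Psi_j$. Hence $u\leq C\Phi_j$, with $C$ independent of $s$ and $j$. By \eqref{LY} and \eqref{super},
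\[
u(x)\leq n+P_1u(x)\leq n+C(r)P_2\Phi_j(p_0)\leq C'(r).
\]
On the other hand, $u(x)\geq v(x)-\varphi(x)\geq2F(s)-2$. Thus $s$ is bounded in terms of $r$.
\end{proof}

\section{Geometry at infinity and uniqueness}\label{s6}

It remains to compare $\tau$ with the distance function. The comparison gives the volume growth. It also shows that the level sets of $\tau$ are small relative to their distance from the base point, which leads to uniqueness. We end with the obstruction stated in the introduction.

\subsection{Riemannian geometry of the solution}

Let $\varphi$ be an admissible solution. Its metric $\omega$ is complete and Ricci-flat, so we may use Bishop--Gromov comparison and two standard inequalities. If $u\geq0$ and $\Delta_\omega u\leq n$ on $M$, the heat kernel lower bound of \cite{LY} gives
\begin{equation}\label{H1}
\fint_{B(x,r)}u\leq C(u(x)+r^2).
\end{equation}
If $u\geq0$ is superharmonic on $B(x,2r)$, the weak Harnack inequality \cite{SC} gives
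\begin{equation}\label{H2}
\fint_{B(x,r)}u\leq Cu(x).
\end{equation}
In both, $C$ depends only on $n$.

Write $d_s=s^{-\gamma/2}d_\omega$ and $\tau_s=\tau/s$, and let $B_s$ denote balls for $d_s$. All $o(1)$ terms below are uniform as $s\to\infty$.

\begin{lemma}\label{low}
If $\frac14\leq\tau_s(x)\leq4$, then $\min(1,|\tau_s(x)-\tau_s(x')|)\leq Cd_s(x,x')+o(1)$ for all $x'\in M$.
\end{lemma}

\begin{proof}
Replacing $x'$ by a point on a minimizing geodesic from $x$, we may assume that $\frac18\leq\tau_s(x')\leq8$. Put $\sigma=\tau(x)$ and $T=F'(\sigma)$. The $\kappa$-psh function $v=v_{T,\ell(T)}+F(\sigma)-T\sigma$ differs from the tangent line $F(\sigma)+T(\tau-\sigma)$ by $o(s^\gamma)$. The excess of $F(\tau)$ over this line is at least $cs^\gamma\min(1,|\tau_s-\tau_s(x)|^2)$, and it is at least $F(\tau)/2$ for $\tau\geq Cs$. Since $\varphi$ is admissible, adding a constant of size $o(s^\gamma)$ to $\varphi-v$ gives a function $u_x$ with
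\[
u_x\geq cs^\gamma\min(1,|\tau_s-\tau_s(x)|^2),\qquad u_x(x)=o(s^\gamma),\qquad\Delta_\omega u_x\leq n.
\]
Construct $u_{x'}$ in the same way. Then $u_x+u_{x'}\geq cs^\gamma|\tau_s(x)-\tau_s(x')|^2$ on $M$. Let $r=d_\omega(x,x')$. By \eqref{H1} and volume comparison, the average of $u_x+u_{x'}$ over $B(x,r)\subset B(x',2r)$ is at most $Cr^2+o(s^\gamma)$. The lemma follows.
\end{proof}

For $\frac14\leq\zeta\leq4$ and $0<\delta<\frac1{16}$, put $Z_\zeta=\{|\tau_s-\zeta|\leq\delta\}$.

\begin{lemma}\label{avg}
For $s\geq s(\delta)$ we have $\fint_{Z_\zeta}\fint_{Z_\zeta}d_s\leq C\delta$, with $C$ independent of $\delta$ and $\zeta$.
\end{lemma}

\begin{proof}
For a small fixed $c$, the form $\eta=\omega_0+cs^{-1}\ddb\tau^2$ is K\"ahler on $\{\frac18\leq\tau_s\leq8\}$. There it is uniformly equivalent to $\omega_0+s^{-1}\dtau$, and $\eta^n$ is comparable to $\mu/s$. Let $0\leq\chi\leq1$ be a function of $\tau$, equal to $1$ on $Z_\zeta$ and supported in $\{|\tau_s-\zeta|\leq2\delta\}$, with $|\ddb\chi|_\eta\leq C\delta^{-2}s^{-1}$. By \eqref{psi} and integration by parts,
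\begin{align*}
\int\chi\,\omega\wedge\eta^{n-1}&=\int\chi\,(\theta+\ddb F(\tau))\wedge\eta^{n-1}+\int(\varphi+\psi-F(\tau))\ddb\chi\wedge\eta^{n-1}\\
&\leq C\delta s^{1/k}+\delta^{-1}o(s^{1/k}).
\end{align*}
Hence $G=(\tr_\eta\omega)^{1/2}$ satisfies $\fint_{Z_\zeta}G\leq Cs^{1/(2k)}$ for $s\geq s(\delta)$.

The $\omega$-length of a curve is at most the integral of $G$ against its $\eta$-arclength. Write $Z_\zeta=\Sigma\times I$, where $|I|=2\delta s$. Join two points by a minimizing geodesic in the $\Sigma$ direction, followed by a segment in the $I$ direction. The segment inequality \cite{CC} on the fixed compact manifold $\Sigma$ bounds the average $\omega$-length of the first piece by $C\fint_{Z_\zeta}G$. Since $|\partial_\tau|_\eta\leq Cs^{-1/2}$, the average length of the second is at most $C\delta s^{1/2}\fint_{Z_\zeta}G$. For large $s$, the sum is at most $C\delta s^{\gamma/2}$.
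\end{proof}

\begin{proposition}\label{dist}
If $\tau_s(x),\tau_s(x')\in[\frac12,2]$, then $d_s(x,x')\leq C|\tau_s(x)-\tau_s(x')|+o(1)$.
\end{proposition}

\begin{proof}
Fix a small $\epsilon>0$. Take $\delta$ much smaller than $\epsilon$, and then $s$ large. For each $\zeta\in\delta\mathbb{Z}\cap[\frac14,4]$, Lemma \ref{avg} gives a point $x_\zeta\in Z_\zeta$ with $\fint_{Z_\zeta}d_s(x_\zeta,\cdot)\leq C\delta$. Consecutive slabs overlap in a definite fraction of their measure, so
\begin{equation}\label{centers}
d_s(x_\zeta,x_{\zeta'})\leq C|\zeta-\zeta'|.
\end{equation}
On $Z=\{\frac14\leq\tau_s\leq4\}$ put $e(x)=d_s(x,x_{\zeta(x)})$, where $\zeta(x)$ is a grid point nearest to $\tau_s(x)$. Then $\fint_Ze\leq C\delta$.

We claim that $Z_\zeta\subset B_s(x_\zeta,\epsilon)$ for grid points $\zeta\in[\frac13,3]$. If not, since $Z_\zeta$ is connected, it contains a point $x$ with $d_s(x,x_\zeta)=\epsilon$. Let $B=B_s(x,c_0\epsilon)$, where $c_0$ is a small constant. By Lemma \ref{low}, $|\tau_s-\zeta|\leq Cc_0\epsilon+2\delta$ on $B$. So $B\subset Z$, and \eqref{centers} gives $e\geq\epsilon/2$ on $B$. Thus $\mu(B)\leq C\delta s/\epsilon$.

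On the other hand, by \eqref{centers}, a ball $B_s(x,C)$ contains $\{e\leq1\}$, which has at least half the measure of $Z$. Bishop--Gromov comparison gives $\mu(B)\geq c\epsilon^{2n}s$. This is a contradiction for small $\delta$. The claim and \eqref{centers} prove the proposition.
\end{proof}

Summing Proposition \ref{dist} over dyadic scales gives an upper bound for the distance from $p_0$, and Lemma \ref{low} gives a lower bound. With \eqref{vol}, we obtain
\begin{equation}\label{growth}
C^{-1}\tau^{\gamma/2}\leq d_\omega(p_0,\cdot)\leq C\tau^{\gamma/2},\qquad C^{-1}R^{2/\gamma}\leq\mu(B(p_0,R))\leq CR^{2/\gamma}
\end{equation}
for large $\tau$ and $R$.

\subsection{Uniqueness}

\begin{theorem}\label{unique}
Any two admissible solutions differ by a constant.
\end{theorem}

\begin{proof}
Let $\varphi_1,\varphi_2$ be admissible, with metrics $\omega_1,\omega_2$, and put $u=\varphi_2-\varphi_1$. The two metrics have the same volume form $\mu$. By the arithmetic--geometric mean inequality,
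\[
\Delta_{\omega_1}u\geq0,\qquad\Delta_{\omega_2}u\leq0.
\]
So the maxima $m_\pm(s)=\max_{M_s}(\pm u)$ are attained at points $x_\pm$ with $\tau(x_\pm)=s$. Put $O(s)=m_+(s)+m_-(s)=\osc_{M_s}u$.

Fix $0<\delta<\frac12$, let $s$ be large, and put $s'=(1+\delta)s$. By Lemma \ref{low} and Proposition \ref{dist}, there are $c_1,c_2>0$, independent of $\delta$, such that for either metric and every $x$ with $\tau(x)=s$,
\[
Z:=\{|\tau_s-1|\leq c_2\delta\}\subset B_s(x,c_1\delta)\subset B_s(x,2c_1\delta)\subset\{|\tau_s-1|\leq\delta\}.
\]
By \eqref{vol}, these four sets have comparable measures. Apply \eqref{H2} to $m_+(s')-u$ at $x_+$ with the metric $\omega_1$, and to $m_-(s')+u$ at $x_-$ with the metric $\omega_2$. This gives
\[
\fint_Z\big(m_\pm(s')\mp u\big)\leq C\big(m_\pm(s')-m_\pm(s)\big).
\]
Adding the two inequalities, we find $O(s')\leq C(O(s')-O(s))$. Thus
\[
O((1+\delta)s)\geq(1+c)O(s)\quad\text{for }s\geq s(\delta),
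\]
with $c$ independent of $\delta$. If $u$ is not constant, then $O(s)$ grows faster than every power of $s$. This contradicts $|u|\leq C\tau^\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Theorems \ref{exist} and \ref{complete} give (1) and (2), and \eqref{growth} gives (3). Let $\varphi'$ be as in (4). It satisfies the hypotheses of Proposition \ref{step} at every large scale, for fixed $A,\lambda$ and a fixed small $\beta$. Hence $\osc_{M_s}(\varphi'-F(\tau))=o(s^\gamma)$, so $\varphi'$ is admissible. Theorem \ref{unique} gives $\omega'=\omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Combine Proposition \ref{classes}(2) with Theorem \ref{thmB}.
\end{proof}

\begin{remark}
The metric depends only on $\mathfrak{c}$ and $\mu$. Indeed, suppose that $\kappa$ and $\kappa'$ both represent $\mathfrak{c}$ as in Definition \ref{cpt}. On a common modification, their classes differ by a combination of divisors over $D$. So $\kappa'-\kappa=\ddb u$ on $M$ with $u=O(\tau)$, and Theorem \ref{thmB}(4) applies.
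\end{remark}

\subsection{An obstruction}

We now drop the semipositivity assumption. The decomposition \eqref{psi} did not use it.

\begin{proposition}\label{obs}
Suppose that $L$ is not pseudoeffective, and let $\kappa$ be as in Definition \ref{cpt}. Then every K\"ahler metric $\omega=\kappa+\ddb\varphi$ on $M$ has finite volume. In particular, $\omega^n\neq\mu$, and $\omega$ is not both complete and Ricci-flat.
\end{proposition}

\begin{proof}
By Lamari's criterion \cite{Lam}, $L$ has negative degree with respect to some Gauduchon metric $\omega_D$ on $D$. Solving a linear equation on $D$ \cite{Gau}, we may choose the Hermitian metric on $\mathcal{O}_{\Mb}(D)$ so that $\tr_{\omega_D}\alpha|_D<0$. Extend $\omega_D$ to a Hermitian metric on $\Mb$. The hyperplanes $\ker\partial\tau$ converge to $TD$ along $D$. Hence, for $s_0$ and $\lambda$ large, $\theta+\lambda'\alpha$ has negative trace on $\ker\partial\tau$ whenever $\tau\geq s_0$ and $\lambda'\geq\lambda$.

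Write $\omega=\theta+\ddb u$. Suppose that $u-\lambda\tau$ attains its maximum over $\{s_0\leq\tau\leq s_1\}$ at a point with $\tau>s_0$. There $du=\lambda'd\tau$ for some $\lambda'\geq\lambda$, and $\ddb(u-\lambda'\tau)\leq0$ on $\ker\partial\tau$. This gives $0<\omega\leq\theta+\lambda'\alpha$ on $\ker\partial\tau$, a contradiction.

Thus $u\leq\lambda\tau+C$, and $\omega$ extends to a closed positive current on $\Mb$. Its non-pluripolar Monge--Amp\`ere mass is finite \cite{BEGZ}, so $\int_M\omega^n<\infty$. Finally, $\mu$ has infinite mass, and a complete noncompact manifold with nonnegative Ricci curvature has infinite volume \cite{Yau76}.
\end{proof}

\end{document}
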